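\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\half}{\tfrac12}
\newcommand{\PI}{\ensuremath{\mathrm{P}_{\mathrm I}}}
\newcommand{\PIg}{\ensuremath{\mathrm{P}_{\mathrm I}^{(g)}}}
\newcommand{\PII}{\ensuremath{\mathrm{P}_{\mathrm{II}}}}
\newcommand{\PIII}{\ensuremath{\mathrm{P}_{\mathrm{III}'}}}

\begin{document}
\title[Irrationality of values of Painlev\'e transcendents]
{Irrationality of Values of Painlev\'e's\\ First Three Transcendents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of the first Painlev\'e equation, or a non-rational
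solution of the second with a rational parameter, passes through at most one
point $(t,q,q')$ with rational coordinates. The same holds over imaginary
quadratic fields, and for the member of order $2g$ of the first hierarchy over
all fields of degree at most $g$. For the third equation with rational
parameters we exclude two rational points with different values of $t^2$, a
quotient of $\tau$-functions being counted among the coordinates. At a corner
of the Weyl chamber Witte's transformation removes this extra coordinate.
\end{abstract}

\maketitle

Much is known about the transcendence of Painlev\'e's functions, and very
little about that of their values. The functions are in general irreducible to
classical ones \cite{Ni,UW}. They are related to one another by B\"acklund
transformations and by the folding transformations \cite{TOS}, of which those of
Gambier for \PII{} and of Witte \cite{Wi} for \PIII{} are examples, and there
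are strong theorems excluding further algebraic relations \cite{NP,EN}. Whether
the arithmetic of elliptic functions also extends to them is a question raised
recently in \cite{JLR}, where it is studied in finite characteristic. In
characteristic zero the simplest case concerns the solution
$q=t^3/6+t^8/336+\cdots$ of the equation \PI,
\begin{equation}
   q''=6q^2+t\ .
\label{PI}
\end{equation}
To our knowledge it has not been shown that $q(1)$ and $q'(1)$ cannot both be
rational.

What can be said by standard methods is the following. The solutions of \PI{}
and \PII{} have order at most $\rho=5/2$ and $\rho=3$ respectively \cite{GLS}.
By the Schneider--Lang theorem (see \cite{Wa}) a transcendental solution
therefore has at most $\rho[K:\Q]$ points $(t,q,q')$ with coordinates in a
number field $K$ containing the parameter. This decides nothing about any
particular value. For an elliptic function the addition theorem makes
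infinitely many points out of two, so that any such bound suffices, but no
addition theorem is available here. For \PIII, whose solutions are in general
branched at the origin, the Schneider--Lang theorem does not apply.

We show here that for \PI{} and \PII{} a second rational point never exists,
apart from the rational solutions of \PII{} (Theorem \ref{main} and Corollary
\ref{lambert}). One such point can always be prescribed as an initial
condition, so this is best possible. It is the analogue of Lambert's theorem on
$e^t$ and $\tan t$. The corresponding results for \PIII{} are Theorem
\ref{third} and Corollary \ref{corner}. We prove irrationality only, and the
transcendence of these values remains open.

The proofs take place in the spectral variable $\lambda$ instead of $t$. Two
points on one solution give two linear systems related by a gauge matrix which
is entire in $\lambda$. Gasbarri \cite{Ga} applied transcendence theory to the
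values of such a matrix, for a given pair of isomonodromic systems over $\Q$.
Our aim is to show that the pair does not exist. For \PI{} and \PII{} the gauge
matrix yields a linear relation between divergent series with essentially
integral coefficients, and this makes a block Hankel determinant too small. The
use of Hankel determinants goes back to Borel and P\'olya \cite{Po}, our upper
bound follows the pattern of Laurent's interpolation determinants \cite{La}, and
the non-vanishing is a form of Shidlovskii's lemma \cite{Sh}. For \PIII{} the
gauge matrix would consist of $E$-functions with a forbidden singularity, a
type of argument due to B\'ezivin and Robba \cite{BR} and Andr\'e \cite{An}.

We begin with the linear problems for the first two equations \cite{FN,JM}, in
Schr\"odinger form. A prime denotes the derivative in $t$. The systems
$\Psi'=B\Psi$ and $\Psi_\lambda=A\Psi$ with
\begin{equation}
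   B=\begin{pmatrix}0&1\\ \lambda+u&0\end{pmatrix},\qquad
   A=\begin{pmatrix}-\half a'&a\\ (\lambda+u)a-\half a''&\half a'\end{pmatrix}
\label{lax}
\end{equation}
are compatible when $u(t)$ and $a(\lambda,t)$ satisfy
\begin{equation}
   -\half a'''+2(\lambda+u)a'+u'a=1\ .
\label{string}
\end{equation}
For \PI{} one takes $u=2q$ and $a=2(\lambda-q)$. More generally let
$a=2\lambda^g+\cdots$ be a polynomial in $\lambda$ of degree $g\geq1$. Then
(\ref{string}) is the Lenard recursion. It expresses the coefficients of $a$ as
differential polynomials in $u$ and ends, after one integration, with an
equation of order $2g$ for $u$. This is the member \PIg{} of the first
hierarchy, and we regard the constants of integration as its parameters.

The equation \PII, $q''=2q^3+tq+\alpha$, is equivalent to
\begin{equation}
   q'=p-q^2-\half t,\qquad p'=2qp+v_1,\qquad v_1=\alpha+\half\ .
\label{PII}
\end{equation}
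Here $p'''=(6p-2t)p'-p$, so (\ref{string}) holds with $u=q'+q^2=p-\half t$ and
$a=p/\lambda-2$. The matrix $A$ now has a simple pole at $\lambda=0$, with
residue
\begin{equation}
   \begin{pmatrix}-qp-\half v_1&p\\ -q(qp+v_1)&qp+\half v_1\end{pmatrix}.
\label{res}
\end{equation}
We put
\[
   r=2g+3\ \text{ for \PIg},\qquad r=3\ \text{ for \PII},\qquad
   s=2/r,\qquad \lambda=k^2\ .
\]
If the parameters lie in a number field $K\subset\C$, a \emph{$K$-point} of a
solution is a point $t\in K$ where it is holomorphic and has Cauchy data in
$K$, taken together with these data. At such a point $u$ and the coefficients
of $A$ lie in $K$.

Consider a solution which is holomorphic along a path starting at $t_0$, and
define $G(\lambda,t)$ by $G'=BG$ and $G(\lambda,t_0)=1$. Then $\det G=1$, the
matrix $G$ is entire in $\lambda$ and of exponential type in $k$, and
\begin{equation}
   G_\lambda=A(t)G-GA(t_0)\ ,
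\label{gauge}
\end{equation}
because the difference of the two sides solves $X'=BX$ and vanishes at $t_0$.

We shall multiply $G$ by divergent series. Let $\cB$ be the set of formal sums
$\sum_{j\in\Z}f_jk^j$ such that, for some $C$ and all $j\geq0$,
\[
   |f_j|\leq C^{j+1}j^{-j},\qquad |f_{-j}|\leq C^{j+1}j^{j/r}\qquad(0^0=1)\ .
\]
Since $r>1$, the inequalities
\begin{equation}
   i^ij^j\leq(i+j)^{i+j}\leq2^{i+j}i^ij^j
\label{elem}
\end{equation}
show that the coefficients of a product are absolutely convergent sums obeying
bounds of the same kind. Thus $\cB$ is a commutative ring, and it contains the
entire functions of exponential type in $k$. We write $[f]_j$ for the
coefficient of $\lambda^j$ in a series in $\lambda$. An even element of $\cB$
satisfies
\begin{equation}
   |[f]_j|\leq C^{j+1}j^{-2j},\qquad |[f]_{-j}|\leq C^{j+1}j^{sj}\ .
\label{even}
\end{equation}
A series in $K((1/k))$ will be called \emph{almost integral} if there is an
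integer $d\geq1$ such that every $d^{|j|+1}f_j$ is an algebraic integer. This
property is preserved by sums, products and inverses.

The Riccati equation $m'+m^2=\lambda+u$ has a unique formal solution $m=k+\mu$
with $\mu=\sum_{j\geq1}\mu_jk^{-j}$. The $\mu_j$ are differential polynomials
in $u$ over $\Q$. Set
\[
   \psi=(1,m)^{T},\qquad \chi=am-\half a'\ .
\]

\begin{proposition}\label{series}
The series $m$ and $1/(m(k)-m(-k))$ belong to $\cB$, and at a $K$-point they
are almost integral. One has
\begin{gather}
   \psi_\lambda=(A-\chi)\psi\ ,\label{eigen}\\
   \chi(k,t)+\chi(-k,t)=O(k^{-2}),\qquad
   \chi(k,t)-\chi(k,t_0)=\frac{t-t_0}{2k}+O(k^{-2})\ .\label{chi}
\end{gather}
Moreover $E=\exp\int_{t_0}^t\mu\,dt=1+O(1/k)$ belongs to $\cB$, and in this
ring
\begin{equation}
   G(k^2,t)\,\psi(k,t_0)=e^{k(t-t_0)}E(k,t)\,\psi(k,t)\ .
\label{transport}
\end{equation}
\end{proposition}

\begin{proof}
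Differentiation of the Riccati equation gives $m_\lambda'+2mm_\lambda=1$. The
Riccati equation also shows that $\chi''+2m\chi'$ is the left side of
(\ref{string}). Hence $\epsilon=m_\lambda-\chi'$ satisfies
$\epsilon'+2m\epsilon=0$, and the highest power of $k$ shows that $\epsilon=0$.
That is,
\begin{equation}
   m_\lambda=\chi'=a'm+a(\lambda+u-m^2)-\half a''\ ,
\label{lric}
\end{equation}
which is (\ref{eigen}). The second part of (\ref{chi}) follows from
$\chi'=m_\lambda$. The first holds because $-\chi(k)-\chi(-k)$ is the
logarithmic $\lambda$-derivative of $\det(\psi(k),\psi(-k))$.

Now rewrite (\ref{lric}) as
\begin{equation}
   \mu=\frac1{2k}\left[u-\mu^2+\frac{a'}{a}(k+\mu)-\frac{a''}{2a}
        -\frac{1+\partial_k\mu}{2ka}\right].
\label{fixed}
\end{equation}
The rational functions $a'/a$ and $a''/a$ are $O(k^{-2})$, and
$1/a=O(k^{3-r})$. Each coefficient of the right side therefore involves only
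earlier coefficients of $\mu$, and iteration from $\mu=0$ converges formally.
At a $K$-point the substitution $k\mapsto k/d$, for a suitable integer $d$,
makes all coefficients of this equation algebraic integers. So $\mu$ is almost
integral.

For $N\geq1$ put $R=CN^{1/r}$ and $\|f\|=\sum_{j=0}^N|f_{-j}|R^{-j}$. This is a
submultiplicative seminorm on $\C[[1/k]]$. If $C$ is large and $\|\mu\|\leq1$,
the right side of (\ref{fixed}) has seminorm at most $c(R^{-1}+NR^{-r})$, with
$c$ independent of $N$ and $C$. Taking $C$ larger still, we get $\|\mu\|\leq1$
for all the iterates and every $N$, uniformly for $t$ near the path. It follows
that $\|E\|$ and $\|2k/(m(k)-m(-k))\|$ are bounded independently of $N$. As
$|f_{-N}|\leq\|f\|R^N$, all three series lie in $\cB$.

These uniform bounds allow termwise differentiation in $t$. The right side $Z$
of (\ref{transport}) satisfies $Z'=BZ$, so that $(G^{-1}Z)'=0$, and it equals
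$\psi(k,t_0)$ at $t_0$.
\end{proof}

Let the path end at $t_1\neq t_0$. From now on the subscripts $0$ and $1$ on
$A,m,\psi,\chi$ refer to the two ends, and $G=G(\lambda,t_1)$. For $2\times2$
matrices define
\begin{equation}
   \nabla P=P_\lambda-A_1P+PA_0\ ,
\label{nabla}
\end{equation}
so that $\nabla G=0$. The rational solutions of \PII{} are singled out by the
next result.

\begin{proposition}\label{irred}
Unless the solution is a rational solution of \PII, the space of $2\times2$
matrices over $\C(\lambda)$ has no proper non-zero subspace stable under
$\nabla$.
\end{proposition}

\begin{proof}
Over $\C((1/k))$ the four matrices of rank one
\[
   P_{\epsilon\delta}=\psi_1(\epsilon k)\,\bigl(-m_0(\delta k),\,1\bigr),
   \qquad \epsilon,\delta=\pm1\ ,
\]
form a basis. By (\ref{eigen}) and (\ref{chi}),
\[
   \nabla P_{\epsilon\delta}=-\Bigl[(\epsilon+\delta)\chi_0(k)
      +\epsilon\frac{t_1-t_0}{2k}+O(k^{-2})\Bigr]P_{\epsilon\delta}\ .
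\]
As $\chi_0=\pm2k^{r-2}+\cdots$, the four multipliers are distinct modulo
$O(k^{-2})$, whereas $f_\lambda/f=O(k^{-2})$ for every non-zero
$f\in\C((1/k))$. The four lines are thus pairwise non-isomorphic differential
modules, and any stable subspace is a sum of some of them.

A proper non-zero stable subspace defined over $\C(\lambda)$ is also invariant
under $k\mapsto-k$. It is therefore a plane spanned by some
$P_{\epsilon\delta}$ and $P_{-\epsilon,-\delta}$. The determinant is a
non-degenerate quadratic form on this plane, with these two matrices spanning
its isotropic lines. Those lines are defined over an extension of degree at
most two, and so $m_0$ is quadratic over $\C(\lambda)$. By (\ref{eigen}) every
branch of $m_0$ is the ratio of the components of a solution of
$\Psi_\lambda=A_0\Psi$. Hence $m_0$ is unramified wherever $A_0$ is
holomorphic. A quadratic function has at least two branch points, which is a
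contradiction for \PIg. For \PII{} the branch points are $0$ and $\infty$, so
$m_0\in\C(k)$.

In the latter case let $y=y_1(k)\psi_0$ be a vector of coprime polynomials with
$y_1$ monic. For $k\neq0$ the vectors $y(k)$ and $y(-k)$ are independent, since
distinct solutions of a Riccati equation do not meet at a regular point. By
(\ref{transport}),
\[
   e^{-k(t-t_0)}G(k^2,t)y(k)=y_1(k)E(k,t)\psi(k,t)\ .
\]
The left side is entire in $k$ and the right side lies in $\C((1/k))^2$, so
both are polynomials. The first component is monic. Consequently there is a
monic differential operator $L$ in $t$ such that $Le^{k(t-t_0)}$ is the
solution of $f''=(k^2+u)f$ with Cauchy data $y(k)$ at $t_0$. This gives
\[
   (\partial_t^2-u)L=L\,\partial_t^2\ ,
\]
so $\partial_t^2$ preserves $\ker L$. A non-zero eigenvalue $k^2$ on $\ker L$
would make $Le^{kt}$ and $Le^{-kt}$ dependent, which they are not. Hence
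$\ker L$ consists of polynomials in $t$. If $W$ is their Wronskian, comparison
of coefficients in the last identity gives $u=-2(\log W)''$. Then
$p=u+\half t$ is a non-zero rational function, and $q=(p'-v_1)/2p$ is rational.
\end{proof}

Suppose now that both ends of the path are $K$-points. We call an embedding
$\iota:K\to\C$ \emph{good} if the images of the two points are again joined,
along some path, by a solution of the equation with the conjugate parameters.
The inclusion of $K$ in $\C$ is good, and so is its complex conjugate.

\begin{theorem}\label{main}
Let a solution of \PIg, or a non-rational solution of \PII, have $K$-points at
$t_0\neq t_1$. Then the proportion $\theta$ of good embeddings of $K$ satisfies
\[
   \theta\leq\frac1{g+1}\ \text{ for \PIg},\qquad
   \theta\leq\frac{25}{26}\ \text{ for \PII}\ .
\]
\end{theorem}

\begin{proof}
There are five steps. Throughout, $n$ is a large integer, and the constants
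$C$, $d$ and those implied by $O(\cdot)$ in numerical estimates are independent
of $n$ and of all running indices.

\smallskip
\emph{Step 1: two linear forms which annihilate $G$.}
Put $\langle P\rangle_\infty=\det(\psi_1,P\psi_0)$. Then
$\langle G\rangle_\infty=0$ in $\cB$, by (\ref{transport}). Define series
$S_{ij}\in K((1/\lambda))$ by
\[
   m_1=S_{11}+S_{21}m_0,\qquad m_0m_1=S_{12}+S_{22}m_0\ .
\]
They are found by replacing $k$ with $-k$, subtracting, and dividing by
$m_0(k)-m_0(-k)$. By Proposition \ref{series} they are almost integral and lie
in $\cB$ under every embedding of $K$. Also $S=O(\lambda)$. If $y$ and $z$ are
the upper and lower rows of $P$, written as columns, then
\begin{equation}
   \langle P\rangle_\infty=(1,\,m_0)\,(z-Sy)\ .
\label{form}
\end{equation}
Let $\xi$ and $\eta$ be the rows of $G$. Using (\ref{form}) at $k$ and at $-k$
we obtain
\begin{equation}
   S\xi=\eta,\qquad \det(\xi,\eta)=1\ .
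\label{relation}
\end{equation}

For \PII{} we need a second form. The symmetry $(q,\alpha)\mapsto(-q,-\alpha)$
changes $v_1$ into $1-v_1$, so we may assume that $v_1$ is not a positive
integer. The residue (\ref{res}) has the eigenvector $(1,q)^T$ with eigenvalue
$-\half v_1$. There is then a unique power series $\varphi(\lambda)$ with
$\varphi(0)=(1,q)^T$ such that $\lambda^{-v_1/2}\varphi$ solves
$\Psi_\lambda=A\Psi$. It converges under every embedding. The $l$-th step of
its recurrence inverts a matrix of determinant $l(l-v_1)$, and therefore at a
$K$-point
\begin{equation}
   d^{\,l+1}\pi_l\,[\varphi]_l\ \text{ is integral, where }\
   \pi_l=\prod_{i=1}^l i(i-v_1)\ .
\label{frob}
\end{equation}
Let $\varphi_0,\varphi_1$ be these series at the two ends. The vector
$(1,q)^T\exp\int q\,dt$ solves $\Psi'=B\Psi$ at $\lambda=0$. With (\ref{gauge})
and uniqueness, this shows that $G\varphi_0$ is a constant multiple of
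$\varphi_1$. So $\langle P\rangle_0=\det(\varphi_1,P\varphi_0)$ satisfies
$\langle G\rangle_0=0$.

\smallskip
\emph{Step 2: a zero estimate.}
There is an integer $c\geq0$ with the following property. If $P\neq0$ is a
polynomial matrix of degree at most $n$, with
$\langle P\rangle_\infty=O(k^{-2I})$ at infinity and
$\langle P\rangle_0=O(\lambda^J)$ at the origin, then
\begin{equation}
   2I+J<2n+2c\ .
\label{zero}
\end{equation}
For \PIg{} we always take $J=0$ and omit the second condition.

To see this put $P^{[j]}=(\lambda\nabla)^jP$ for $0\leq j\leq3$. These are
polynomial matrices of degree at most $n+O(1)$. By Proposition \ref{irred} they
are independent over $\C(\lambda)$, so the $4\times4$ determinant $W(\lambda)$
of their entries is a non-zero polynomial. Since $A_1$ is traceless,
\[
   \langle\nabla P\rangle_\infty
      =(\partial_\lambda+\chi_0+\chi_1)\langle P\rangle_\infty,\qquad
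   \langle\lambda\nabla P\rangle_0
      =(\lambda\partial_\lambda-v_1)\langle P\rangle_0\ .
\]
Thus $\langle P^{[j]}\rangle_\infty=O(k^{-2I+O(1)})$ and
$\langle P^{[j]}\rangle_0=O(\lambda^J)$. The coefficient of $P_{21}$ in
$\langle P\rangle_0$ equals $1$ at $\lambda=0$, so $\lambda^J$ divides $W$. At
infinity we compute $W$ in the coordinates $P_{11}$, $P_{12}$,
$\langle P\rangle_\infty(k)$, $\langle P\rangle_\infty(-k)$. This change of
coordinates has determinant $\pm(m_0(k)-m_0(-k))$, and we find
$\deg W\leq2n-2I+O(1)$. This proves (\ref{zero}).

\smallskip
\emph{Step 3: the determinant.}
Choose an even $J$ with $0\leq J\leq n$ and put $I=n-\half J+c$. For a vector
$y\in\cB^2$ which is entire in $\lambda$, let $P_y$ be the matrix with upper
row $y$ and lower row $\sum_{j\geq0}[Sy]_j\lambda^j$. We consider $2I+J$ linear
functionals $\ell$ of $y$:
\begin{itemize}
\item the two components of $[Sy]_{-i}$ for $1\leq i\leq I$, to which we give
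      the weight $i(\ell)=i$;
\item the coefficients $[\langle P_y\rangle_0]_l$ for $0\leq l<J$, to which we
      give the weight $i(\ell)=0$.
\end{itemize}
If $y$ is a polynomial vector of degree less than $n$, then $P_y$ has degree at
most $n$. By (\ref{form}) and (\ref{zero}), the functionals cannot all vanish
on such a $y\neq0$. Hence $2n$ of them can be chosen so that
\[
   D=\det\bigl[\ell(\lambda^je_b)\bigr]_{\ell;\ 0\leq j<n,\ b=1,2}
\]
is a non-zero element of $K$, where $e_1,e_2$ is the standard basis. As $S$ is
almost integral, (\ref{frob}) shows that for a suitable $d$
\begin{equation}
   d^{\,n^2}\,\Pi\,D\ \text{ is an algebraic integer, where }\
   \Pi=\prod_{l<J}\pi_l^2\neq0\ .
\label{integer}
\end{equation}

Under any embedding $\iota$ we have $|\iota\pi_l|\leq C^nn^{2l}$. From
(\ref{even}) and the convergence of $\varphi_0,\varphi_1$ we also have
$|\iota\ell(\lambda^je_b)|\leq C^nn^{s(i(\ell)+j)}$. The weights of the rows add
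up to at most $I(I+1)$, and the exponents $j$ of the columns to $n(n-1)$.
Therefore
\begin{equation}
   \log|\iota\Pi|\leq2J^2\log n+O(n^2),\qquad
   \log|\iota D|\leq s(I^2+n^2)\log n+O(n^2)\ .
\label{any}
\end{equation}

\smallskip
\emph{Step 4: the good embeddings.}
Fix a good embedding and omit it from the notation, $G$ now being the gauge
matrix of the conjugate solution. If $F\in\cB$ is entire in $\lambda$, then
$SF\xi=F\eta$ is entire by (\ref{relation}), and $P_{F\xi}=FG$. Hence every
$\ell$ vanishes on $F\xi$. The identity $y=\det(y,\eta)\xi+\det(\xi,y)\eta$
then gives
\begin{equation}
   \ell(\lambda^je_b)=\sum_{\nu\geq0}\ell(\lambda^\nu\eta)\,
      \bigl[\det(\xi,\lambda^je_b)\bigr]_\nu\ .
\label{factor}
\end{equation}
In this way the $2n$ columns of $D$ are expressed through the Taylor
coefficients of one scalar function each, instead of two. Applying (\ref{even})
and (\ref{elem}) to $\eta$, $S\eta$ and $\xi$, we get
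\[
   |\ell(\lambda^\nu\eta)|\leq C^{n+\nu}n^{s\,i(\ell)}\nu^{s\nu},\qquad
   \bigl|[\det(\xi,\lambda^je_b)]_\nu\bigr|\leq C^{\nu+1}n^{2j}\nu^{-2\nu}\ .
\]
Moreover $C^{2\nu}\nu^{-(2-s)\nu}\leq e^{O(n)}n^{-(2-s)\nu}$ for all
$\nu\geq0$. The Cauchy--Binet expansion of (\ref{factor}) thus converges
absolutely, and
\[
   |D|\leq e^{O(n^2)}\,n^{sI(I+1)+2n(n-1)}
      \sum_{0\leq\nu_1<\cdots<\nu_{2n}}n^{-(2-s)(\nu_1+\cdots+\nu_{2n})}\ .
\]
The sum equals $n^{-(2-s)n(2n-1)}\prod_{i=1}^{2n}(1-n^{-(2-s)i})^{-1}$.
Consequently a good embedding satisfies
\begin{equation}
   \log|\iota D|\leq\bigl[s(I^2+n^2)-(2-s)n^2\bigr]\log n+O(n^2)\ .
\label{good}
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
The norm of the non-zero algebraic integer (\ref{integer}) has modulus at least
one. By (\ref{any}) and (\ref{good}),
\begin{equation}
   (2-s)\,\theta\,n^2\leq s(I^2+n^2)+2J^2+O(n^2/\log n)\ .
\label{final}
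\end{equation}
For \PIg{} we have $J=0$, and $n\to\infty$ gives
$\theta\leq2s/(2-s)=1/(g+1)$. For \PII{} we have $s=2/3$ and take
$J=2\lfloor n/13\rfloor$. Then $I/n\to12/13$, and we obtain
$\frac43\theta\leq\frac23\cdot\frac{313}{169}+\frac8{169}$, that is
$\theta\leq25/26$.
\end{proof}

\begin{corollary}\label{lambert}
Let $K$ be $\Q$ or an imaginary quadratic field. Let $q$ be a solution of \PI,
or a non-rational solution of \PII{} with $\alpha\in K$. Then there is at most
one $t\in K$ at which $q(t)$ and $q'(t)$ both lie in $K$.

If $K\subset\C$ is any number field and a solution of \PIg{} has $K$-points at
two values of $t$, then $[K:\Q]\geq g+1$, and $[K:\Q]\geq2g+2$ when
$K\not\subset\mathbb R$.
\end{corollary}

\begin{proof}
The inclusion and its complex conjugate are good. They are distinct when
$K\not\subset\mathbb R$, and in the first statement there are no other
embeddings.
\end{proof}

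\begin{remark}
In particular the solution of (\ref{PI}) with $q(0)=q'(0)=0$ has $q(t)$ or
$q'(t)$ irrational at every rational $t\neq0$ which is not a pole. By contrast,
the autonomous equation $q''=6q^2$ has the solution $t^{-2}$, with infinitely
many rational points.
\end{remark}

\begin{remark}
The constant $25/26$ has not been optimised, but the rows coming from
$\lambda=0$ are indispensable. With $J=0$ the inequality (\ref{final}) for
\PII{} reads $\theta\leq1$. This cannot be improved by using the matrices
$A_0,A_1$ alone, since for the Airy solutions ($v_1=0$, $p=0$) the matrix $A$
has rational coefficients at every rational $t$.
\end{remark}

We turn to \PIII, in the conventions of \cite{Ok,Wi}. The Hamiltonian with
parameters $\mathbf v=(v_1,v_2)$ is given by
\[
   tH_{\mathbf v}=q^2p^2-(q^2+v_1q-t)p+\half(v_1+v_2)q\ ,
\]
and the equations of motion are
\begin{equation}
   tq'=2q^2p-q^2-v_1q+t,\qquad
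   tp'=-2qp^2+(2q+v_1)p-\half(v_1+v_2)\ .
\label{PIII}
\end{equation}
Let $\sigma_1,\sigma_3$ be the Pauli matrices. The linear problem has the form
\cite{JM}
\begin{equation}
   A=\half t\sigma_3+\frac{U}{\lambda}+\frac{V}{\lambda^2},\qquad
   B=\half\lambda\sigma_3+M\ ,
\label{lax3}
\end{equation}
where $U,V,M$ are traceless, $\det V=-\frac14$, and $U-tM$ is diagonal. It is
compatible when
\begin{equation}
   V'=[M,V],\qquad U'=[M,U]+\half[\sigma_3,V]\ .
\label{comp3}
\end{equation}
The gauge matrix $G$ is defined as before, and is now of exponential type in
$\lambda$. The following result limits its arithmetic.

\begin{proposition}\label{Efun}
Let $K$ be $\Q$ or an imaginary quadratic field. For $j=0,1$ let
$A_j=\half t_j\sigma_3+U_j/\lambda+V_j/\lambda^2$ be traceless with
coefficients in $K$ and $\det V_j=-\frac14$, and let $t_1\neq0,\pm t_0$.
Suppose that $G_\lambda=A_1G-GA_0$ has an entire solution of exponential type,
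with $\det G=1$, such that $G(0)$ is a scalar multiple of a matrix over $K$.
Then $A_1$ is diagonal.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the ring of those $f\in K[[\lambda]]$ for which
$d^{\,j+1}j!\,[f]_j$ is an algebraic integer for all $j$, with some integer
$d\geq1$. We first construct the formal solutions at $\lambda=0$. After a
constant conjugation over $K$, the matrix $\lambda^2A_j$ has polynomial entries
$a_{il}$ and equals $\half\sigma_3$ at the origin. The equation
\[
   \lambda^2\mu_\lambda=a_{21}-2a_{11}\mu-a_{12}\mu^2
\]
determines $\mu\in\lambda K[[\lambda]]$ by a recurrence without divisions, so
that $d^{\,i}[\mu]_i$ is integral for some $d$. Let $\beta$ be the part of
$\lambda^{-2}(a_{11}+a_{12}\mu)$ with non-negative powers. The series
$f=\exp\int_0^\lambda\beta\,d\lambda$ lies in $\mathcal H$, by Leibniz's rule
applied to $f_\lambda=\beta f$. We take $f\cdot(1,\mu)^T$ as a first column,
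construct the second in the same way, and undo the conjugation. This gives a
matrix $Y_j$ over $\mathcal H$ with
\[
   \partial_\lambda Y_j=A_jY_j-Y_j\Theta_j,\qquad
   \Theta_j=\half(\lambda^{-2}+\kappa_j\lambda^{-1})\sigma_3\ .
\]
Its determinant is a non-zero constant, so $Y_j^{-1}$ also has entries in
$\mathcal H$.

The power series $X=Y_1^{-1}GY_0$ satisfies $X_\lambda=\Theta_1X-X\Theta_0$.
The double pole forces its off-diagonal entries to vanish. Its diagonal entries
are non-zero at the origin and satisfy
$\lambda x_\lambda=\pm\half(\kappa_1-\kappa_0)x$, so they are constant. By the
hypothesis on $G(0)$, a constant multiple of $G=Y_1XY_0^{-1}$ has its entries
in $\mathcal H$. These entries satisfy linear differential equations over
$K(\lambda)$ and are of exponential type. All embeddings of $K$ give the same
absolute value, so they are $E$-functions.

Andr\'e's theorem \cite[Part I, \S4]{An} states that an $E$-function satisfies
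a non-zero linear differential equation with polynomial coefficients for which
the origin is at worst a regular singular point. Hence the span $\mathcal F$ of
the entries of $G$ over $\C(\lambda)$ is a differential module which is regular
at the origin. The surjection $P\mapsto\operatorname{tr}(G^{-1}P)$, from the
matrices over $\C(\lambda)$ to $\mathcal F$, carries the operator (\ref{nabla})
into $\partial_\lambda$. Over $\C((\lambda))$ the matrices $Y_1e_{12}Y_0^{-1}$
and $Y_1e_{21}Y_0^{-1}$, where $e_{12},e_{21}$ are matrix units, span stable
lines with irregular singularities. They must therefore lie in the kernel, once
scalars are extended to $\C((\lambda))$. So $\dim\mathcal F\leq2$.

If $\dim\mathcal F=1$, then $G=fP$ with $f$ entire and $P$ a matrix of coprime
polynomials. From $f^2\det P=1$ we see that $\det P$ has no zeros, so $f$ is
constant. The leading coefficient $G_*\neq0$ of the polynomial $G$ then
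satisfies $t_1\sigma_3G_*=t_0G_*\sigma_3$, which contradicts $t_1\neq\pm t_0$.

If $\dim\mathcal F=2$, the plane spanned by the two matrices of rank one above
is defined over $\C(\lambda)$. As in Proposition \ref{irred}, the directions of
the columns of $Y_1$ are algebraic of degree at most two and unramified for
$\lambda\neq0,\infty$. They are unramified at the origin as well, being series
in $\lambda$, and so they are rational. Represent them by vectors $y_\pm$ of
coprime polynomials. The two directions are distinct at the origin and cannot
meet at a regular point, so $\det(y_+,y_-)$ is a non-zero constant. It follows
that $\partial_\lambda y_\pm=(A_1\mp\chi)y_\pm$ for one rational function
$\chi$. The leading coefficients of $y_\pm$ are therefore eigenvectors of
$t_1\sigma_3$ with opposite eigenvalues, and are independent. Thus
$\deg y_++\deg y_-=0$. The $y_\pm$ are then multiples of the two coordinate
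vectors, and $A_1$ is diagonal.
\end{proof}

The hypothesis on $G(0)$ brings in one further quantity,
\begin{equation}
   \Omega=\exp\int_{t_0}^{t_1}\frac{v_1+q-2qp}{t}\,dt\ .
\label{Omega}
\end{equation}
Define $\tau,\tau_+,\tau_-$ by $(\log\tau)'=H_{\mathbf v}$ and
$(\log\tau_\pm)'=H_{(v_1+1,v_2\pm1)}$, all evaluated on the same solution
$(q,p)$. These are the $\tau$-functions at $\mathbf v$ and at two neighbouring
lattice points \cite{Ok,FW}, and $\Omega$ is the ratio of the values of
$t^{v_1}\tau_+\tau_-/\tau^2$ at $t_1$ and $t_0$.

\begin{theorem}\label{third}
Let $K$ be $\Q$ or an imaginary quadratic field, and let $\mathbf v\in K^2$.
Let $(q,p)$ be any solution of (\ref{PIII}), holomorphic along a path in
$\C\setminus\{0\}$ from $t_0$ to $t_1\neq\pm t_0$. If $(t,q,p)\in K^3$ at both
ends of the path, then $\Omega\notin K$.
\end{theorem}

\begin{proof}
Put $b=\half(v_1+v_2)-qp$ and $c=\half(v_1-v_2)-q(p-1)$, and take
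\[
   U=\begin{pmatrix}-\half v_2&b\\ c&\half v_2\end{pmatrix},\qquad
   V=\begin{pmatrix}p-\half&-p\\ p-1&\half-p\end{pmatrix},\qquad
   tM=U+\half q\sigma_3\ .
\]
The conditions (\ref{comp3}) become
\[
   tp'=b(p-1)+cp,\qquad tb'=qb-tp,\qquad tc'=-qc-t(p-1)\ ,
\]
and these follow from (\ref{PIII}). The eigenvectors of $V$ are $(1,1)^T$ and
$(p,p-1)^T$, and their determinant is constant. The first is also an
eigenvector of $M$, with eigenvalue $(v_1+q-2qp)/2t$. So $G(0)$ multiplies it
by a square root $\omega$ of $\Omega$. Since $G(0)V_0=V_1G(0)$ and $\det G=1$,
the matrix $G(0)$ sends the second eigenvector at $t_0$ to $\omega^{-1}$ times
the second eigenvector at $t_1$. If $\Omega\in K$, then $\omega G(0)$ is a
matrix over $K$ and Proposition \ref{Efun} applies. But $V$ is never diagonal.
\end{proof}

At $\mathbf v=(0,0)$ one has $tp'=-2qp(p-1)$, so $\Omega$ is the ratio of the
values of $\sqrt{p(p-1)}$ at the two ends. This radical is made rational by
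Witte's transformation \cite{Wi}, which relates the origin to the corner
$(-1,0)$ of the Weyl chamber. If $Q(T)$ solves \PIII{} at that corner, that is
\begin{equation}
   \Bigl(T\frac{d}{dT}\Bigr)^2\log Q=Q^2-\frac{T^2}{Q^2}\ ,
\label{cornereq}
\end{equation}
then the transformation has $t=4T$ and
\[
   p=-\frac{(Q^2-T)^2}{4TQ^2},\qquad\text{so that}\qquad
   \sqrt{p(p-1)}=\frac{Q^4-T^2}{4TQ^2}\ .
\]
This leads to a statement with no extra coordinate.

\begin{corollary}\label{corner}
Let $K$ be $\Q$ or an imaginary quadratic field. Let $Q$ be a solution of
(\ref{cornereq}) with $Q^4\not\equiv T^2$, holomorphic and non-zero along a
path in $\C\setminus\{0\}$ from $T_0$ to $T_1\neq\pm T_0$. Then
$(T,\,Q^2,\,d\log Q/dT)$ does not lie in $K^3$ at both ends. In particular a
branch of $Q$ on the positive axis has at most one rational point
$(T,Q,dQ/dT)$ with $Q\neq0$.
\end{corollary}

\begin{proof}
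The transformed $q$ may have poles where $Q^4=T^2$, so we use a gauge which is
regular there. With $t=4T$ and $Q^2=Te^{2w}$, equation (\ref{cornereq}) becomes
the radial sinh-Gordon equation $(tw')'=\half\sinh2w$. This is (\ref{comp3})
for
\[
   U=tM=tw'\sigma_1,\qquad
   V=\frac12\begin{pmatrix}-\cosh2w&\sinh2w\\ -\sinh2w&\cosh2w\end{pmatrix}.
\]
Suppose that both triples lie in $K^3$. Then $t$, $e^{2w}$ and $w'$ lie in $K$
at both ends. With $\delta=w(t_1)-w(t_0)$ we have $G(0)=\exp(\delta\sigma_1)$,
and the entries of $e^\delta G(0)$ are $\half(e^{2\delta}\pm1)\in K$. By
Proposition \ref{Efun}, $w'=\sinh2w=0$ at $t_1$. Then $w$ is constant, by
uniqueness, and $Q^4\equiv T^2$.
\end{proof}

\begin{remark}
The last proof allows $t_0=0$ when $w$ is holomorphic at the origin. So if
$e^{2w(0)}\in K\setminus\{\pm1\}$, there is no non-zero $t\in K$ at which $w$
is holomorphic and $e^{2w}$ and $w'$ both lie in $K$.
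\end{remark}

\begin{remark}
We expect that a solution of \PI{} or \PII{} which is not rational never has
two points with algebraic coordinates. The obstacle is visible in (\ref{any}):
nothing is gained at an embedding that is not good, and we do not know that the
conjugates of two points on one solution again lie on one solution. By Theorem
\ref{main} that property would imply the expected statement for algebraic
parameters. We have not treated the fourth, fifth and sixth equations.
\end{remark}

\end{document}
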